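\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsfonts,mathtools}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{A logarithmic upper bound on the number of small cuspidal eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Otal and Rosas conjectured that a finite area hyperbolic surface of genus $g\ge2$ with $n\ge1$ cusps has at most $2g-3$ cuspidal eigenvalues in $(0,\frac14]$. They proved the bound $2g-3+n$, and Mondal proved the conjecture near a boundary stratum of the moduli space. We show that, on the whole moduli space, the number of these eigenvalues is at most $C^g\log(n+1)$, where $C$ is an absolute constant. It is also at most $Cg\log(2+\frac ng+\frac1s)$, where $s$ is the length of the shortest closed geodesic that stays non-contractible when the punctures are filled in. Finally, these eigenvalues satisfy $\sum\sqrt{1/4-\lambda}\le Cg$, uniformly in the number of cusps and in the metric.
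\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal M_{g,n}$ be the moduli space of complete, connected, orientable hyperbolic surfaces of finite area, with genus $g$ and $n\ge1$ punctures. For $S\in\mathcal M_{g,n}$, let $\Delta\le0$ be the Laplace operator and let $\bar S$ be the closed Riemann surface obtained by filling in the punctures.

\begin{defn}
A \emph{cuspidal eigenfunction} of $S$ is a nonzero real solution $f\in L^2(S)$ of $\Delta f+\lambda f=0$ whose mean over every closed horocycle vanishes. We call $f$ and $\lambda$ \emph{small} if $\lambda\le\frac14$. The cuspidal eigenvalues, repeated according to multiplicity, are $\lambda_1^c(S)\le\lambda_2^c(S)\le\cdots$, and $N(S)$ is the number of small ones.
\end{defn}

Huxley \cite{Hu} and Otal \cite{O} showed that $N(S)=0$ in genus $0$ and $1$, so we assume $g\ge2$ throughout. Otal also showed that a small cuspidal eigenvalue has multiplicity at most $2g-3$. These results led to the following problem.

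\smallskip
\textbf{Conjecture (Otal--Rosas \cite{OR}).} \emph{Every $S\in\mathcal M_{g,n}$ satisfies $N(S)\le2g-3$.}
\smallskip

Following Mondal \cite{M}, put
\[
\mathcal C^t_{g,n}(k)=\{S\in\mathcal M_{g,n}:\lambda^c_k(S)>t\},
\]
with $\lambda_k^c=\infty$ if there are fewer than $k$ cuspidal eigenvalues. The main theorem of \cite{M} has three parts. The sets $\mathcal C^{1/4}_{g,n}(k)$ are open. The set $\mathcal C^{1/4}_{g,n}(2g-2)$ contains all surfaces near the boundary stratum $\bigcup_{i=1}^n\mathcal M_{0,3}\cup\mathcal M_{g-1,2}$. The set $\mathcal C^{1/4}_{g,n}(2g-1)$ contains all surfaces near $\mathcal M_{0,n+1}\cup\mathcal M_{g,1}$.

For arbitrary $n$ and on the whole moduli space, the best bound we know of in the literature is that of \cite[Th\'eor\`eme 2]{OR},
\begin{equation}\label{OR}
N(S)\le2g-3+n.
\end{equation}
It was extended to Riemannian surfaces in \cite{BMM} and to pseudo-Laplacians in \cite{BMP}. The proof of \eqref{OR} counts cuspidal and residual eigenvalues together, and such a count must be linear in $n$. Indeed, by Hide and Thomas \cite[Theorem 1.3]{HT}, there is $b>0$ such that every surface with $n>g$ has at least $b(2g-2+n)$ small eigenvalues.

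We show that the cuspidal count grows at most logarithmically. Call a closed geodesic of $S$ \emph{essential} if it is not null-homotopic in $\bar S$, and let $s(S)$ be the least length of an essential geodesic.

\begin{thm}\label{T1}
There is an absolute constant $C$ such that, for all $g\ge2$, $n\ge1$ and $S\in\mathcal M_{g,n}$:
\begin{enumerate}
\item[\textbf{(i)}] $N(S)\le C^g\log(n+1)$;
\item[\textbf{(ii)}] $N(S)\le Cg\log\big(2+\frac ng+\frac1{s(S)}\big)$.
\end{enumerate}
In particular $\mathcal C^{1/4}_{g,n}(k)=\mathcal M_{g,n}$ for every $k>C^g\log(n+1)$.
\end{thm}

Combined with \cite{HT}, this shows that in fixed genus only a proportion $O(\frac{\log n}{n})$ of the small eigenvalues can be cuspidal. If the eigenvalues are weighted, the dependence on $n$ disappears altogether.

\begin{thm}\label{T2}
There is an absolute constant $C$ such that, for all $g\ge2$, $n\ge1$ and $S\in\mathcal M_{g,n}$,
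\[
\sum_{i=1}^{N(S)}\sqrt{\tfrac14-\lambda_i^c(S)}\ \le\ Cg .
\]
In particular $\mathcal C^{t}_{g,n}(k)=\mathcal M_{g,n}$ whenever $t<\frac14$ and $k>Cg/\sqrt{1/4-t}$.
\end{thm}

The order $g$ is optimal for every $n$ (Remark \ref{sharp}). The inequality has the shape of the critical Lieb--Thirring inequality on the line \cite{W}. We do not prove the conjecture. A logarithm remains in Theorem \ref{T1}, and near the strata considered in \cite{M} the bounds of that paper are sharper than ours.

Here is an outline of the proofs. We cover $\bar S$ by $O(g)$ discs and collars, and attach to a small cuspidal eigenfunction $f$ an \emph{amplitude} on each piece. By Otal's work, nodal domains of $f$ are incompressible in $\bar S$. Inside a piece, the level sets of $f$ therefore obey the isoperimetric inequality of a hyperbolic cylinder, however many punctures the piece contains. The rearrangement method of Talenti \cite{T} (compare Chiti \cite{Ch}) then bounds the mass of $f$ by its squared amplitudes, with a logarithmic loss. In the other direction, Bessel's inequality shows that the squared amplitudes of an orthonormal family on one piece have bounded sum. Tubes around very short essential geodesics may hold almost all the mass of $f$. To remove them we select eigenfunctions whose signs agree there.

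Section \ref{S2} contains the geometric and topological preliminaries, and \S\ref{S3} treats a single eigenfunction. Theorem \ref{T2} is proved in \S\ref{S4} and Theorem \ref{T1} in \S\ref{S5}.

\section{Preliminaries}\label{S2}
The letters $C,c$ denote positive absolute constants, which may change from line to line. We fix $\eps=\frac1{200}$. The area measure of $S$ is $\mu$, and $A=\mu(S)=2\pi(2g-2+n)\ge6\pi$. We give $\bar S$ its own hyperbolic metric, with area measure $\bar\mu$. By the Schwarz lemma, the inclusion $S\to\bar S$ does not increase lengths. The measures $|\nabla\eta|^2d\mu$ and $|\Delta\eta|\,d\mu$ are conformally invariant, so they can be computed in either metric.

For a small eigenvalue $\lambda$ we write $\nu=\sqrt{1/4-\lambda}\in[0,\frac12)$. Cuspidal eigenfunctions and their derivatives decay exponentially in the cusps \cite{I}.

\subsection{Tubes and cusps}
We refer to \cite[Chapter 4]{Bu} for the thick/thin decomposition. Let $\gamma$ be a simple closed geodesic of $S$ or of $\bar S$, of length $\ell<t\le1$, and let $r$ be the signed distance to $\gamma$. Put
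\[
\T^t(\gamma)=\{\ell\cosh r<t\}.
\]
This annulus has area at most $2t$. It is foliated by the \emph{circles} $r=\mathrm{const}$, of length $\ell\cosh r$. In a cusp, the word circle means a horocycle of length less than $1$. On either surface, the annuli $\T^1(\gamma)$ and these cusp neighborhoods are embedded and disjoint.

For $x\in S$, let $w(x)$ be the length of the circle through $x$, and put $w(x)=1$ if there is none. Then $\log w$ is $1$-Lipschitz, and $w$ is comparable to the minimum of $1$ and the injectivity radius. In $\T^1(\gamma)$ we have $d\mu=w\,dr\,d\vartheta$ with $\vartheta\in\mathbb R/\mathbb Z$, and $w(r)/w(r')\le2e^{|r|-|r'|}$. Hence, for $0<p\le1$,
\begin{equation}\label{wint}
\int_{w_1\le w\le w_2}dr\le2\log\frac{2w_2}{w_1},\qquad
\int_{w<t}w^p\,dr\le\frac{4t^p}{p}.
\end{equation}

Suppose that the ball $B(x,R)\subset S$ lies in $\T^1(\gamma)$ or in a cusp neighborhood, and fix a lift $\tilde x\in\mathbb H$ of $x$. Then a point $y$ has at most
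\begin{equation}\label{lifts}
Ce^{R/2}\big(w(x)w(y)\big)^{-1/2}
\end{equation}
lifts within distance $R$ of $\tilde x$. In a tube this follows from $\cosh d\ge1+\frac12\sigma^2\cosh r\cosh r'$, where $d$ is the distance between two points and $\sigma$ is the distance between their projections to the axis. In a cusp it follows from $\cosh d=1+|z-z'|^2/(2\operatorname{Im}z\operatorname{Im}z')$. Consequently, for any $x\in S$, the unit ball about $\tilde x$ covers each point of $S$ at most $C/w(x)$ times.

An \emph{essential tube} is a set $\T^\eps(\gamma)\subset S$ with $\gamma$ essential, simple and of length less than $\eps$. There are at most $3g-3+n\le A$ of them. For $0<\delta\le1$, let $S_\delta$ be obtained from $S$ by deleting those points of essential tubes at which $w<\delta$.

\subsection{A covering of the closed surface}
Suppose that a loop of length $d\le1$ through $x\in\bar S$ is freely homotopic to a nonzero power of a geodesic $\bar\gamma$ of length $\ell$. Then $\ell\cosh \operatorname{dist}(x,\bar\gamma)\le2\sinh\frac d2<2d$. The core $\gamma$ of an essential tube is homotopic in $\bar S$ to a simple geodesic $\bar\gamma$ of length less than $\eps$. It follows that
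\begin{equation}\label{incl}
\overline{\T^{\eps}(\gamma)}\subset\T^{2\eps}(\bar\gamma),\qquad
\overline{\T^{2\eps}(\gamma)}\subset\T^{4\eps}(\bar\gamma).
\end{equation}

We define \emph{pieces} $Y_\alpha\subset W_\alpha\subset\bar S$ of two kinds.
\begin{itemize}
\item \emph{Collars.} For each simple closed geodesic $\bar\gamma$ of $\bar S$ of length less than $\eps$, put $Y_\alpha=\T^{4\eps}(\bar\gamma)$ and $W_\alpha=\T^1(\bar\gamma)$. We also put $Y'_\alpha=\T^{8\eps}(\bar\gamma)$.
\item \emph{Discs.} Outside the collars $Y_\alpha$, the injectivity radius of $\bar S$ is at least $\eps/2$. Take a maximal $\eps/8$-separated subset of this region. Around each of its points, let $Y_\alpha$ and $W_\alpha$ be the discs of radii $\eps/8$ and $\eps/4$.
\end{itemize}
There are at most $Cg$ pieces, and at most $3g-3$ of them are collars. The sets $Y_\alpha$ cover $\bar S$. The sets $W_\alpha$ have bounded overlap, so the areas $A_\alpha=\mu(W_\alpha\cap S)$ satisfy $\sum A_\alpha\le CA$. For a collar, $W_\alpha\setminus Y_\alpha$ is covered by at most $C$ discs $Y_\beta$.

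Choose smooth functions $0\le\eta_\alpha\le1$, compactly supported in $W_\alpha$, whose first two derivatives are bounded by $C$ in the metric of $\bar S$. We require $\eta_\alpha=1$ on $Y_\alpha$ for a disc, and on $\T^{1/2}(\bar\gamma)$ for a collar. Put
\[
\chi_\alpha=\eta_\alpha^2,\qquad E_\alpha=S\cap\supp d\eta_\alpha .
\]
Then $\bar\mu(E_\alpha)\le2$, and by \eqref{incl} the set $E_\alpha$ meets no essential tube.

\subsection{Nodal domains}
Let $f$ be a small cuspidal eigenfunction. Its nodal domains are the components of $\{f\neq0\}$. We use two facts from \cite[Lemmas 1 and 6]{O}: the closure of $f^{-1}(0)$ in $\bar S$ is a finite graph, and each nodal domain has negative Euler characteristic. Note that $f$ changes sign near each of its zeros and near each puncture.

An essential tube is \emph{active} for $f$ if one of its circles contains no zero of $f$. The first part of the next lemma is also due to Otal; we include the argument.

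\begin{lem}\label{nodal}
\textbf{(a)} For every nodal domain $\Omega$, the map $\pi_1(\Omega)\to\pi_1(\bar S)$ is injective.

\textbf{(b)} Every circle of length less than $\eps$ outside the active tubes contains a zero of $f$.

\textbf{(c)} A collar $W_\alpha$ contains at most two active tubes.
\end{lem}

\begin{proof}
(a) If not, a Jordan curve in $\Omega$ bounds a disc $D\subset\bar S$ that is not contained in $\Omega$. Then $f$ changes sign in $D$, so $D$ contains a whole nodal domain $\Omega'$. Since $\Omega'$ is not simply connected, it too violates (a). It yields a disc $D'\subset D$ that contains fewer nodal domains than $D$. This cannot continue indefinitely.

(b) In an essential tube this is the definition. Any other such circle is nontrivial in $\pi_1(S)$ and trivial in $\pi_1(\bar S)$. By (a) it cannot lie in a nodal domain.

(c) Nodal domains have nonabelian fundamental group, so by (a) none of them is contained in $W_\alpha$. Suppose that $c_1,c_2,c_3$ are circles without zeros, lying in three different essential tubes, in this order along $W_\alpha$. The annulus between $c_1$ and $c_2$ contains a puncture. If $f$ had the same sign on $c_1$ and $c_2$, this annulus would contain a nodal domain of the other sign. So the signs differ, and the same holds for $c_2$ and $c_3$. But then the nodal domain of $c_2$ lies between $c_1$ and $c_3$, a contradiction.
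\end{proof}

\subsection{Mean values}
Let $k\ge0$ be a compactly supported radial kernel on $\mathbb H$, and let $K_x(y)$ be the sum of $k(d(\tilde x,\tilde y))$ over the lifts $\tilde y$ of $y$. Selberg's mean value property \cite[Chapter 1]{I} gives
\begin{equation}\label{mean}
\langle f,K_x\rangle=\hat k(\lambda)f(x),\qquad
\hat k(\lambda)=2\pi\int_0^\infty k(r)\,\omega_\lambda(r)\sinh r\,dr .
\end{equation}
Here $\omega_\lambda$ is the spherical function. By Mehler's formula \cite[Chapter 7]{Le}, uniformly for $\lambda\in[0,\frac14]$,
\begin{equation}\label{mehler}
\omega_\lambda(r)=\frac{\sqrt2}{\pi}\int_0^r\frac{\cosh\nu t}{\sqrt{\cosh r-\cosh t}}\,dt\ \ge\ c\,r e^{-r/2}.
\end{equation}
Fix a smooth nonzero kernel supported in the unit ball, so that $\hat k(\lambda)\ge c$. We may differentiate \eqref{mean} in $x$. Thus $f(x)$, and the derivative of $f$ at $x$ in any unit direction, have the form $\hat k(\lambda)^{-1}\langle f,K\rangle$, where $K$ does not depend on $f$ and
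\begin{equation}\label{kernel}
\supp K\subset B(x,1),\qquad \|K\|_\infty\le\frac C{w(x)},\qquad \|K\|_2^2\le\frac C{w(x)}.
\end{equation}
The last bound follows from the second one and $\|K\|_1\le C$.

\section{Mass distribution of a small cuspidal eigenfunction}\label{S3}
In this section $f$ is a fixed small cuspidal eigenfunction. For a bounded function $h$ on $S$, let
\[
h^*(a)=\inf\{\tau\ge0:\mu(|h|>\tau)\le a\},\qquad a>0,
\]
be its decreasing rearrangement. We shall use the norm
\[
[h]=\int_0^1h^*(a)\,da=\sup_{\mu(X)\le1}\int_X|h|\,d\mu .
\]

\begin{defn}
The \emph{amplitude} of $f$ on the piece $\alpha$ is
\[
\theta_\alpha(f)=[\chi_\alpha f]+B_\alpha(f),\qquad\text{where}\quad
B_\alpha(f)^2=\int_{E_\alpha}f^2\,d\bar\mu .
\]
\end{defn}

\subsection{Mass distribution over level sets}

\begin{lem}\label{hardy}
Let $\psi\ge0$ be smooth on $\bar S$ and compactly supported in some $W_\alpha$. Put
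\[
h=\psi|f|,\qquad V(t)=e^{t/2}h^*(e^t),\qquad q=\int_S|\nabla\psi|^2f^2\,d\mu .
\]
Then $h^*$ is locally Lipschitz on $(0,\infty)$, and $\int_{\mathbb R}V'(t)^2dt\le q$. If $W_\alpha$ is a disc, then also $\int_0^1h^*(a)^2da\le8q$.
\end{lem}

\begin{proof}
For almost every $\tau>0$, the set $\{h>\tau\}$ is relatively compact in $S$ and has smooth boundary. Each component $U$ lies in a nodal domain $\Omega$ and in $W_\alpha$. By Lemma \ref{nodal}(a), the image of $\pi_1(U)$ in $\pi_1(\Omega)$ is cyclic, and it is trivial if $W_\alpha$ is a disc. The same then holds for its image in $\pi_1(S)$. So $U$ lifts isometrically to $\mathbb H$ or to a cyclic quotient of $\mathbb H$.

Each of these surfaces carries a vector field of length at most $1$ and divergence $1$. One can take $\tanh r\,\partial_r$ on a hyperbolic cylinder, and $-y\partial_y$ in the other cases. Hence the length of $\partial U$ is at least $\mu(U)$. In $\mathbb H$ we also have the classical isoperimetric inequality. Put $I(a)=a$ if $W_\alpha$ is a collar, and $I(a)=\sqrt{a^2+4\pi a}$ if it is a disc. As $I$ is subadditive, the curve $\{h=\tau\}$ has length at least $I(\mu(h>\tau))$.

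Let $a<a'$ and $X=\{h^*(a')<h<h^*(a)\}$, so that $\mu(X)\le a'-a$. The coarea formula gives
\begin{equation}\label{coarea}
I(a)\big(h^*(a)-h^*(a')\big)\le\int_X|\nabla h|\,d\mu\le\Big((a'-a)\int_X|\nabla h|^2d\mu\Big)^{1/2}.
\end{equation}
Since $|\nabla h|$ is bounded, $h^*$ is locally Lipschitz. Letting $a'\to a$ and integrating, we obtain $\int_0^\infty I(a)^2(h^*)'(a)^2da\le\int_S|\nabla h|^2d\mu$. On the other hand, Green's formula gives
\[
\int_S|\nabla h|^2d\mu=\lambda\int_Sh^2d\mu+q\le\frac14\int_{\mathbb R}V^2dt+q .
\]
The function $V$ tends to $0$ at $\pm\infty$, so
\[
\int_0^\infty a^2(h^*)'(a)^2da=\int_{\mathbb R}\big(V'-\tfrac12V\big)^2dt=\int_{\mathbb R}\big(V'^2+\tfrac14V^2\big)dt .
\]
This proves $\int V'^2\le q$. For a disc we get the stronger inequality
\[
\int_{\mathbb R}V'^2dt+4\pi\int_{\mathbb R}e^{-t}\big(V'-\tfrac12V\big)^2dt\le q .
\]
Since $V^2\le8V'^2+8(V'-\frac12V)^2$, it follows that $\int_0^1(h^*)^2da=\int_{-\infty}^0V^2dt\le8q$.
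\end{proof}

\begin{lem}\label{weak}
For every piece and every $a\ge1$,
\[
(\chi_\alpha f)^*(a)^2\le C\,\theta_\alpha(f)^2\,a^{-1-\nu}.
\]
\end{lem}

\begin{proof}
Put $h=\chi_\alpha|f|$, $F(a)=\int_0^ah^*$ and $\phi=\log\chi_\alpha$. On $\{h>0\}$,
\[
-\Delta h=\lambda h-2\nabla\phi\cdot\nabla h+(|\nabla\phi|^2-\Delta\phi)h .
\]
Let $\tau>0$ be a regular value of $h$. We integrate this identity over $\{h>\tau\}$, using
$\int_{h>\tau}\nabla\phi\cdot\nabla h=-\int_{h>\tau}(h-\tau)\Delta\phi$. Since $\chi_\alpha=\eta_\alpha^2$, we have
\[
\chi_\alpha\big(|\Delta\phi|+|\nabla\phi|^2\big)d\mu\le C\big(|\Delta\eta_\alpha|+|\nabla\eta_\alpha|^2\big)d\mu\le C\,\mathbf 1_{E_\alpha}d\bar\mu .
\]
Therefore
\[
\int_{h=\tau}|\nabla h|\le\lambda\int_{h>\tau}h\,d\mu+b,\qquad b=CB_\alpha(f).
\]
With $X$ as in \eqref{coarea}, the coarea formula now gives
\[
\int_X|\nabla h|^2d\mu\le\big(h^*(a)-h^*(a')\big)\big(\lambda F(a')+b\big).
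\]
Insert this in \eqref{coarea} and let $a'\to a$. We find $-a^2F''\le\lambda F+b$ almost everywhere.

Let $p=(1-\nu)/2$ and $H=F+6b$. As $p(1-p)\ge\max(\lambda,\frac3{16})$, we have $-a^2H''\le p(1-p)H$. This says that $a^pH'-pa^{p-1}H$ is nondecreasing. That function is nonpositive for $a\ge A$, where $H'=0$, so it is nonpositive everywhere. Thus $aH'\le pH$. For $a\ge1$ we conclude that $H(a)\le H(1)a^p$ and $h^*(a)=H'(a)\le H(1)a^{p-1}$. Finally $H(1)\le C\theta_\alpha(f)$.
\end{proof}

\subsection{Mass distribution over tubes}
In a tube, let $f_0(r)$ be the mean of $f$ over the circle at distance $r$. As in \cite[\S3.2]{M}, the function $u=\sqrt w\,f_0$ satisfies
\begin{equation}\label{ode}
u''=\Big(\nu^2+\frac1{4\cosh^2r}\Big)u .
\end{equation}

\begin{lem}\label{point}
Let $\alpha$ be a collar and $\theta=\theta_\alpha(f)$. At the points of $Y'_\alpha\cap S$ outside the active tubes, $|f|\le C\theta$. In an active tube contained in $Y_\alpha$,
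\[
|f-f_0|\le C\theta\qquad\text{and}\qquad f_0^2+f^2\le C\theta^2w^{\nu-1}.
\]
\end{lem}

\begin{proof}
Let $x\in Y'_\alpha\cap S$. Since $8\eps e^2<\frac12$, we have $\chi_\alpha=1$ on $B(x,2)$. Unit balls have area less than $4$, so \eqref{kernel} gives $|f|+|\nabla f|\le C\theta/w$ on $B(x,1)$. If $w(x)\ge\eps$, this yields $|f(x)|\le C\theta$. If $w(x)<\eps$, it shows that $f$ oscillates by at most $C\theta$ on the circle through $x$. Together with Lemma \ref{nodal}(b), this proves the first two estimates.

On the boundary circles $r=\pm r_0$ of an active tube we have $w=\eps$, hence $|u|\le C\theta$. The maximum principle for \eqref{ode} gives
\[
|u(r)|\le C\theta\,\frac{\cosh(\nu r/2)}{\cosh(\nu r_0/2)}\le C\theta\,w^{\nu/2}.
\]
The last estimate follows.
\end{proof}

\begin{prop}\label{mass}
For every piece and every $0<\delta\le1$,
\[
\nu\int_{Y_\alpha\cap S}f^2d\mu\le C\theta_\alpha(f)^2,\qquad
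\int_{Y_\alpha\cap S_\delta}f^2d\mu\le C\theta_\alpha(f)^2\log\Big(2+A_\alpha+\frac1\delta\Big).
\]
\end{prop}

\begin{proof}
Write $\theta=\theta_\alpha(f)$ and $h=\chi_\alpha|f|$. By Lemma \ref{weak},
\[
\int_1^\infty(h^*)^2da\le C\theta^2\min\big(1/\nu,\ \log(2+A_\alpha)\big).
\]
For a disc, Lemma \ref{hardy} gives
\begin{equation}\label{disc}
[h]^2\le\int_0^1(h^*)^2da\le CB_\alpha(f)^2,
\end{equation}
and the proposition follows.

For a collar, consider the restriction of $f$ to the part of $Y_\alpha$ outside the active tubes. By Lemma \ref{point} its rearrangement is at most $\min(C\theta,h^*)$, so this part satisfies both estimates. At most two active tubes remain. By Lemma \ref{point} and \eqref{wint}, the integral of $f^2$ over each is at most $C\theta^2/\nu$, and the integral over its intersection with $S_\delta$ is at most $C\theta^2\log(2/\delta)$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}
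We now sum the amplitudes over a family of eigenfunctions. For use in \S\ref{S5}, we assume less than orthonormality. Put $S^\circ=S_{\delta}$ with $\delta=A^{-4}$.

\begin{defn}
A finite family $(f_i)$ of small cuspidal eigenfunctions is \emph{$\Lambda$-bounded} if $\int_{S^\circ}(\sum x_if_i)^2d\mu\le\Lambda\sum x_i^2$ for all real $x_i$.
\end{defn}

An orthonormal family is $1$-bounded. By duality, a $\Lambda$-bounded family satisfies Bessel's inequality
\begin{equation}\label{bessel}
\sum_i\langle f_i,K\rangle^2\le\Lambda\|K\|_2^2\qquad\text{if $K$ vanishes outside $S^\circ$.}
\end{equation}

\begin{lem}\label{sumpoint}
Let $(f_i)$ be $\Lambda$-bounded.

\textbf{(a)} If $x$ lies in no essential tube, then $\sum_if_i(x)^2\le C\Lambda$.

\textbf{(b)} If $x$ lies in an essential tube and $w(x)\ge\frac14A^{-2}$, then
\[
\sum_if_i(x)^2\le\frac{C\Lambda}{w(x)\log(1/w(x))}.
\]
\end{lem}

\begin{proof}
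(a) The unit ball about any such point lies in $S^\circ$. So \eqref{kernel} and \eqref{bessel} give $\sum_i(f_i^2+|\nabla f_i|^2)\le C\Lambda/w$ outside the essential tubes. This suffices if $w(x)\ge\eps$. Otherwise every $f_i$ has a zero on the circle $\Gamma$ through $x$, by Lemma \ref{nodal}(b). Then $f_i(x)^2\le w(x)\int_\Gamma|\nabla f_i|^2$, and the sum over $i$ is at most $C\Lambda w(x)$.

(b) Let $R=\frac12\log(1/w(x))>2$. On $B(x,R)$ we have
\[
A^{-4}\le w(x)^{3/2}\le w\le w(x)^{1/2}<1,
\]
so this ball lies in $S^\circ\cap\T^1(\gamma)$, where $\gamma$ is the core of the tube. Apply \eqref{mean} with $k=\mathbf 1_{[0,R]}$. By \eqref{mehler}, $\hat k(\lambda)\ge cRe^{R/2}$. By \eqref{lifts},
\[
\|K_x\|_2^2\le\frac{Ce^R}{w(x)}\int_{B(x,R)}\frac{d\mu}{w}\le\frac{CRe^R}{w(x)}.
\]
Now use \eqref{bessel}.
\end{proof}

A collar of $\bar S$ can contain arbitrarily many essential tubes of $S$, and different eigenfunctions may be large near different ones. The logarithm gained in (b) is what allows us to sum over all these locations.

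\begin{prop}\label{sumamp}
If $(f_i)$ is $\Lambda$-bounded, then $\sum_i\theta_\alpha(f_i)^2\le C\Lambda$ for every piece $\alpha$.
\end{prop}

\begin{proof}
For a quantity $P(f)$, write $\|P\|_{\ell^2}=(\sum_iP(f_i)^2)^{1/2}$. Lemma \ref{sumpoint}(a) gives $\|B_\alpha\|_{\ell^2}\le C\sqrt\Lambda$. By \eqref{disc} this proves the proposition for discs. From now on $\alpha$ is a collar and $\theta=\theta_\alpha$.

\smallskip
\emph{Step 1: a dyadic partition of the collar.}
Let $\gamma_1,\dots,\gamma_m$, with $m\ge0$, be the cores of the essential tubes in $Y_\alpha$, in their order along the collar. Let $M_j$ be one of the two components of $\T^{2\eps}(\gamma_j)\setminus\T^\eps(\gamma_j)$. It has width at least $\log2$ and area less than $1$, and it lies in $Y_\alpha$ by \eqref{incl}. The annuli $M_j$ cut $W_\alpha$ into consecutive components $U_0,\dots,U_m$.

Choose a smooth function $\zeta$ on $W_\alpha$ that equals $1+\min(j,m-j)$ on $U_j$, is monotone across each $M_j$, and satisfies $|\nabla\zeta|\le C$ in the metric of $S$. Then $\zeta=1$ outside $Y_\alpha$. Let $D$ run through $1,2,4,\dots$. Choose a smooth partition of unity $(\phi_D)$ on $[1,\infty)$ with $\supp\phi_D\subset(D/2,2D)$ and $|\phi_D'|\le C/D$. Finally let $0\le\chi'\le1$ be smooth, equal to $1$ on $Y_\alpha$ and compactly supported in $Y'_\alpha$, with $\int|\nabla\chi'|^2d\mu\le C$. Put
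\[
\psi_D=\chi'\,\phi_D(\zeta),\qquad h_D=\psi_D|f|,\qquad q_D(f)=\int_S|\nabla\psi_D|^2f^2d\mu .
\]
The support of $\psi_D$ meets at most $CD$ of the annuli $M_j$ and at most $CD$ essential tubes.

We have $\sum_D\psi_D=1$ on $Y_\alpha$, and $W_\alpha\setminus Y_\alpha$ is covered by at most $C$ discs $Y_\beta$. The case of discs and the triangle inequality therefore give
\begin{equation}\label{split}
\|\theta\|_{\ell^2}\le C\sqrt\Lambda+\sum_D\big\|[h_D]\big\|_{\ell^2}.
\end{equation}

There are two bounds for $q_D$:
\begin{equation}\label{qD}
\sum_iq_D(f_i)\le C\Lambda,\qquad\text{and}\qquad
q_D(f)\le C\,\frac{\log D}{D^2}\,\theta(f)^2\quad(D\ge2).
\end{equation}
The first follows from Lemma \ref{sumpoint}(a), because $\int|\nabla\psi_D|^2d\mu\le C$ and $\nabla\psi_D$ vanishes in the essential tubes. For the second, let $D\ge2$. Then $|\nabla\psi_D|\le C/D$, and this gradient vanishes outside a union of annuli $M_j$ of total area at most $CD$. On that union $\chi_\alpha=1$ and $|f|\le C\theta(f)$. By Lemma \ref{weak}, the integral of $f^2$ over it is at most $C\theta(f)^2(1+\int_1^{CD}da/a)$.

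\smallskip
\emph{Step 2: an estimate for $[h_D]$.}
Let $G\ge1$. If $G<\log A$, let $R$ be the set of points with
\[
\tfrac14e^{-2G}\le w\le e^{-G/2}
\]
in those essential tubes that meet $\supp\psi_D$. If $G\ge\log A$, let $R=\emptyset$. The set $R$ does not depend on $f$. By Lemma \ref{sumpoint}(b) and \eqref{wint},
\begin{equation}\label{RD}
\sum_i\int_Rf_i^2\,d\mu\le\frac{C\Lambda}{G}\int_R\frac{d\mu}w\le C\Lambda D .
\end{equation}
We claim that every small cuspidal eigenfunction $f$ satisfies
\begin{equation}\label{key}
[h_D]^2\le C\Big(G\,q_D(f)+\frac1G\int_Rf^2d\mu+e^{-G/2}\,\theta(f)^2\Big).
\end{equation}

Put $V(t)=e^{t/2}h_D^*(e^t)$. Then $[h_D]=\int_{-\infty}^0V(t)e^{t/2}dt$, and Lemma \ref{hardy} gives $|V(t)-V(t')|^2\le q_D|t-t'|$. If $G\ge\log A$, the claim follows from $V(\log A)=0$.

Suppose that $G<\log A$. For $t'\in[-2G,-G]$ we have $[h_D]\le2V(t')+C\sqrt{Gq_D}$. Squaring and averaging over $t'$ gives
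\[
[h_D]^2\le CGq_D+\frac CG\int_{e^{-2G}}^{e^{-G}}h_D^*(a)^2da .
\]
Let $Z$ be the set where $w<\frac14e^{-2G}$ in the active tubes of $Y_\alpha$. By Lemma \ref{nodal}(c), $\mu(Z)\le e^{-2G}$. Hence $h_D^*(a+e^{-2G})\le(h_D\mathbf 1_{S\setminus Z})^*(a)$. So the last integral is at most the supremum of $\int_Xh_D^2\,d\mu$ over all $X\subset S\setminus Z$ with $\mu(X)\le e^{-G}$. Outside $Z\cup R$, Lemma \ref{point} gives $h_D^2\le Ce^{G/2}\theta(f)^2$. The supremum is therefore at most $\int_Rf^2d\mu+Ce^{-G/2}\theta(f)^2$. This proves \eqref{key}.

\smallskip
\emph{Step 3: summation.}
Take $G=G_D=LD^{3/2}$, with $L\ge1$ to be chosen. By \eqref{RD} and \eqref{key},
\[
\big\|[h_D]\big\|_{\ell^2}\le C\sqrt{G_D}\,\big\|\sqrt{q_D}\big\|_{\ell^2}+C\sqrt\Lambda\,D^{-1/4}+Ce^{-G_D/4}\|\theta\|_{\ell^2},
\]
where $C$ does not depend on $L$. We sum over $D=1,2,4,\dots$.

Fix an absolute constant $L$ so large that the third terms add up to at most $\frac14\|\theta\|_{\ell^2}$. The second terms add up to at most $C\sqrt\Lambda$. By the second bound in \eqref{qD}, the first term is at most $CD^{-1/4}\sqrt{L\log D}\,\|\theta\|_{\ell^2}$ for $D\ge2$. So there is an absolute constant $D_0$ such that the first terms with $D>D_0$ add up to at most $\frac14\|\theta\|_{\ell^2}$. By the first bound in \eqref{qD}, those with $D\le D_0$ add up to at most $C\sqrt\Lambda$.

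Now \eqref{split} reads $\|\theta\|_{\ell^2}\le C\sqrt\Lambda+\frac12\|\theta\|_{\ell^2}$. Since the family is finite, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $f_1,\dots,f_{N(S)}$ be orthonormal cuspidal eigenfunctions for the small cuspidal eigenvalues, and let $\nu_i=\sqrt{1/4-\lambda^c_i(S)}$. By Propositions \ref{mass} and \ref{sumamp},
\[
\sum_i\nu_i\le\sum_\alpha\sum_i\nu_i\int_{Y_\alpha\cap S}f_i^2d\mu\le C\sum_\alpha\sum_i\theta_\alpha(f_i)^2\le Cg .\qedhere
\]
\end{proof}

\begin{rem}\label{sharp}
The order $g$ cannot be improved. Glue $g-1$ pairs of pants with very short boundary geodesics into a connected surface with boundary. Double it along all boundary components but one. Between the last component and its mirror image, insert a symmetric annulus with $n$ cusps on its axis of symmetry. The result lies in $\mathcal M_{g,n}$ and has a reflection fixing every puncture. Functions that are odd under this reflection have mean zero on all closed horocycles. Buser's test functions \cite[Theorem 8.1.3]{Bu} on the $g-1$ pairs of pants, extended to odd functions, give $g-1$ cuspidal eigenvalues arbitrarily close to $0$.
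\end{rem}

\section{Proof of Theorem \ref{T1}}\label{S5}
Let $N=N(S)$ and let $f_1,\dots,f_N$ be orthonormal, as above.

\subsection{Proof of (ii)}
For $\delta=\min(1,s(S))$ we have $S_\delta=S$. Propositions \ref{mass} and \ref{sumamp} give
\[
N\le\sum_\alpha\sum_i\int_{Y_\alpha\cap S}f_i^2d\mu\le C\sum_\alpha\log\Big(2+A_\alpha+\frac1\delta\Big).
\]
There are at most $Cg$ pieces, and $\sum A_\alpha\le C(g+n)$. The concavity of the logarithm gives (ii).\qed

\subsection{Proof of (i)}
Rescale the $f_i$ so that
\begin{equation}\label{norm}
\sum_\alpha\theta_\alpha(f_i)^2=1 .
\end{equation}
They remain orthogonal on $S$. By Proposition \ref{mass},
\begin{equation}\label{diag}
\int_{S^\circ}f_i^2\,d\mu\le C\log A .
\end{equation}
We shall find a large subfamily that is $C\log A$-bounded.

In an essential tube $T$, let $c_i$ and $s_i$ be the solutions of \eqref{ode}, for $\nu=\nu_i$, with initial data $(1,0)$ and $(0,1)$ at $r=0$. The function $c_i$ is even and positive. The function $s_i$ is odd, and positive for $r>0$. The circle mean of $f_i$ in $T$ has the form
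\[
(f_i)_0=w^{-1/2}\big(a_{i,T}\,c_i+b_{i,T}\,s_i\big).
\]
Assign two signs $\sigma_T,\sigma'_T\in\{\pm1\}$ to each essential tube, independently and uniformly at random. Let $J$ be the set of indices $i$ such that
\[
\sigma_Ta_{i,T}\ge0\quad\text{and}\quad\sigma'_Tb_{i,T}\ge0\qquad\text{for every tube $T$ active for $f_i$.}
\]
By Lemma \ref{nodal}(c), each $f_i$ has at most $6g-6$ active tubes. So $i\in J$ with probability at least $4^{-(6g-6)}$, and we can fix the signs so that
\begin{equation}\label{J}
|J|\ge4^{-(6g-6)}N .
\end{equation}

Let $z_i$ equal $(f_i)_0$ in the tubes active for $f_i$, and $0$ elsewhere. Put $Z=S\setminus S^\circ$. In each tube, $Z$ is invariant under $r\mapsto-r$, so products of an even and an odd solution integrate to zero over it. By the choice of signs,
\[
\int_Zz_iz_j\,d\mu\ge0\qquad(i,j\in J).
\]
By Lemma \ref{point} and \eqref{norm}, we have $|f_i-z_i|\le C$ and $|z_i|\le Cw^{-1/2}$ on $Z$. There are at most $A$ essential tubes, so \eqref{wint} gives $\int_Zw^{-1/2}d\mu\le8/A$. For distinct $i,j\in J$, orthogonality on $S$ now yields
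\begin{equation}\label{off}
\int_{S^\circ}f_if_j\,d\mu=-\int_Zf_if_j\,d\mu\le-\int_Zz_iz_j\,d\mu+\frac CA\le\frac CA .
\end{equation}

Let $(x_i)_{i\in J}$ be nonnegative. Since $|J|\le A$ by \eqref{OR}, the bounds \eqref{diag} and \eqref{off} give
\[
\int_{S^\circ}\Big(\sum x_if_i\Big)^2d\mu\le C\log A\sum x_i^2+\frac CA\Big(\sum x_i\Big)^2\le C\log A\sum x_i^2 .
\]
For coefficients of arbitrary sign, separate the positive ones from the negative ones. This costs a factor $2$. Thus $(f_i)_{i\in J}$ is $C\log A$-bounded. By \eqref{norm} and Proposition \ref{sumamp},
\[
|J|=\sum_\alpha\sum_{i\in J}\theta_\alpha(f_i)^2\le Cg\log A .
\]
With \eqref{J} this gives $N\le Cg\,4^{6g-6}\log\big(2\pi(2g-2+n)\big)$, which implies (i).\qed

\begin{rem}
Signs need only be chosen for the tubes that meet $Z$. If $S$ has $k$ simple essential geodesics of length less than $A^{-4}$, the proof therefore gives
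\[
N(S)\le C\,4^{\min(k,\,6g-6)}\,g\log A .
\]
The logarithm comes from integrating the bound of Lemma \ref{weak} at $\nu=0$. By Theorem \ref{T2}, a bound on $N(S)$ depending only on $g$ could fail only through eigenvalues tending to $\frac14$. We have not been able to exclude this.
\end{rem}

\begin{thebibliography}{BMM}
\bibitem[BMM]{BMM} W. Ballmann, H. Matthiesen, S. Mondal, Small eigenvalues of surfaces of finite type. Compos. Math. 153 (2017), 1747--1768.

\bibitem[BMP]{BMP} W. Ballmann, S. Mondal, P. Polymerakis, Small eigenvalues of pseudo-Laplacians. arXiv:2512.19248.

\bibitem[Bu]{Bu} P. Buser, Geometry and spectra of compact Riemann surfaces. Progr. Math. 106, Birkh\"auser, 1992.

\bibitem[Ch]{Ch} G. Chiti, A reverse H\"older inequality for the eigenfunctions of linear second order elliptic operators. Z. Angew. Math. Phys. 33 (1982), 143--148.

\bibitem[HT]{HT} W. Hide, J. Thomas, Small eigenvalues of hyperbolic surfaces with many cusps. arXiv:2410.06093.

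\bibitem[Hu]{Hu} M. N. Huxley, Cheeger's inequality with a boundary term. Comment. Math. Helv. 58 (1983), 347--354.

\bibitem[I]{I} H. Iwaniec, Introduction to the spectral theory of automorphic forms. Revista Matem\'atica Iberoamericana, Madrid, 1995.

\bibitem[Le]{Le} N. N. Lebedev, Special functions and their applications. Dover, 1972.

\bibitem[M]{M} S. Mondal, On topological upper-bounds on the number of small cuspidal eigenvalues. arXiv:1406.1076.

\bibitem[O]{O} J.-P. Otal, Three topological properties of small eigenfunctions on hyperbolic surfaces. In: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem[OR]{OR} J.-P. Otal, E. Rosas, Pour toute surface hyperbolique de genre $g$, $\lambda_{2g-2}>1/4$. Duke Math. J. 150 (2009), 101--115.

\bibitem[T]{T} G. Talenti, Elliptic equations and rearrangements. Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 3 (1976), 697--718.

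\bibitem[W]{W} T. Weidl, On the Lieb--Thirring constants $L_{\gamma,1}$ for $\gamma\ge1/2$. Comm. Math. Phys. 178 (1996), 135--146.
\end{thebibliography}
\end{document}
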